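\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{cmain}[main]{Corollary}
\newtheorem{qmain}[main]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{defn}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Free subgroups and branching at infinity]{Free subgroups, random walks, and branching in the Tits boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Tits Alternative, in every dimension and rank, for CAT(0) spaces whose Tits boundary branches discretely. Let $X$ be a proper CAT(0) space of at most exponential growth with finite dimensional Tits boundary, in which every Tits geodesic has finitely many branch points. Then every group of isometries of $X$ fixes a point at infinity, preserves a flat, or contains a quasi-isometrically embedded free group of rank two. In particular, if a group acts geometrically on such a space, then each of its subgroups is virtually abelian or contains a non-abelian free group.

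The main tools are an entropy inequality for the Tits geodesics joining the two ends of a random walk, and a ping-pong criterion that requires no rank one element.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Tits Alternative}
Haettel and Osajda \cite{HO} conjectured that a finitely generated group acting with unbounded orbits on a finite dimensional nonpositively curved complex contains an element with unbounded orbits. Their first motivation is a stronger and older problem: does every subgroup of a CAT(0) group either contain a non-abelian free group or have an abelian subgroup of finite index? This is the \emph{Tits Alternative}. It is open even for closed nonpositively curved manifolds.

The known cases rely on linearity, on hyperplanes, on low dimension, or on some form of negative curvature. We prove the alternative under a local condition on the Tits boundary which involves none of these.

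Endow the boundary $\partial X$ of a proper CAT(0) space with the angular metric. A geodesic $\gamma\colon[0,a]\to\partial X$, with $a<\pi$, \emph{branches at time} $r\in(0,a)$ if for some $a'\in(r,a]$ there is a geodesic $[0,a']\to\partial X$ that agrees with $\gamma$ on $[0,r]$ and nowhere else.

\begin{defn}
A point $\zeta\in\partial X$ is \emph{wild} if some geodesic issuing from $\zeta$ branches at arbitrarily small positive times. Otherwise $\zeta$ is \emph{tame}. The boundary is \emph{tame} if it has at most countably many wild points.
\end{defn}

For example, $\partial X$ is tame if it is a piecewise spherical complex with finitely many shapes. We say that $X$ has \emph{at most exponential growth} if there are $o\in X$ and $C>0$ such that, for all $R\geq1$, the ball $B(o,R)$ is covered by at most $e^{CR}$ balls of radius $1$. A \emph{Schottky group} is a free group of rank two whose orbit maps are quasi-isometric embeddings. Points count as flats.

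\begin{main}\label{A}
Let $X$ be a proper CAT(0) space of at most exponential growth with finite dimensional Tits boundary, and let $G$ be any group of isometries of $X$. Then at least one of the following holds:
\begin{enumerate}
\item $G$ fixes a point of $\partial X$;
\item $G$ preserves a flat of $X$;
\item $G$ contains a Schottky group;
\item the limit set of $G$ contains uncountably many wild points.
\end{enumerate}
In particular, if $\partial X$ is tame then (1), (2) or (3) holds.
\end{main}

The group need not be discrete or finitely generated. The space need not be a complex, geodesically complete, or cocompact. For cocompact spaces the growth and dimension assumptions are automatic, and we obtain the alternative in its strong form.

\begin{cmain}\label{B}
Let $\Gamma$ act geometrically on a proper CAT(0) space with tame boundary. Then every subgroup of $\Gamma$ is virtually abelian or contains a non-abelian free group.
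\end{cmain}

An action is \emph{locally elliptic} if every element has bounded orbits.

\begin{cmain}\label{C}
Let $X$ be as in Theorem~\ref{A}, with tame boundary. Every locally elliptic group of isometries of $X$ fixes a point of $\partial X$ or preserves a flat. Every finitely generated torsion group of isometries fixes a point of $X\cup\partial X$.
\end{cmain}

We do not prove the Tits Alternative for all CAT(0) groups. Theorem~\ref{A} shows that a counterexample would need uncountably many Tits geodesics with infinitely many branch points each.

\subsection{Random walks and Tits geodesics}
Consider a two-sided symmetric random walk on $G$, with increments $(\omega_n)_{n\in\Z}$ and drift $\ell>0$. It has a backward limit $\xi\in\partial X$ and a forward limit $\xi'\in\partial X$, at angle $\pi$ from each other. The proof of Theorem~\ref{A} studies the Tits geodesics from $\xi$ to $\xi'$. It rests on two results, neither of which assumes tameness. The first is a case of Proposition~\ref{p:pingpong}.

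\begin{main}[A gap gives a free group]\label{D}
Let $N\subset\partial X$ be closed in the visual topology and $G$-invariant, and let $0<r<\pi/2$. Suppose that almost surely $N$ contains a point at angle at most $r$ from $\xi$, but no point at angles $r$ and $\pi-r$ from $\xi$ and $\xi'$ respectively. Then $G$ contains a Schottky group.
\end{main}

The second bounds what the initial part of such a geodesic reveals about the future of the walk. Here $I$ denotes mutual information; see Proposition~\ref{p:entropy} for the precise statement.

\begin{main}[Entropy inequality]\label{E}
Let $\gamma$ be a random geodesic from $\xi$ to $\xi'$ which is jointly stationary with the walk. Then, for $0<r<1$,
$$I\big(\omega_1\,;\,((\omega_n)_{n\leq0},\gamma(r))\big)\leq 3C\ell r.$$
\end{main}

If $\xi$ is tame, the left-hand side is constant for small $r$, hence zero. The geodesics from $\xi$ to $\xi'$ then start in directions which are independent of $\xi'$. If there is no Schottky group, Theorem~\ref{D} gives points on these geodesics accumulating at a suitably chosen extremal point. Using independence and Helly's theorem, we show that they approach it from infinitely many asymptotically orthogonal directions, and that this contradicts finite dimensionality.

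\medskip
\noindent\textbf{Organization of the article:}
Section~\ref{s:state} contains examples and a discussion of earlier work. Section~\ref{s:cone} introduces the cone over the Tits boundary and the random walk. In Section~\ref{s:pp} we prove Theorem~\ref{D}. In Section~\ref{s:conf} we define stationary configurations of points at infinity, and in Section~\ref{s:ent} we prove Theorem~\ref{E}. Section~\ref{s:ext} gives two ways to enlarge a configuration. These are combined in Section~\ref{s:proof} to prove Theorem~\ref{A}. The corollaries are deduced in Section~\ref{s:cor}.

\section{Examples, motivations, and state of the art}\label{s:state}

\subsection{Tame boundaries}
In a piecewise spherical complex with finitely many shapes, a small ball around any point is a cone on the link \cite[Chapter I.7]{BH}, so every point is tame. This covers the boundaries of symmetric spaces, Euclidean buildings and visibility spaces. Xie proved that, for cocompact CAT(0) $2$-complexes with rational angles, distinct branch points of the Tits boundary are uniformly far apart \cite[Theorem 4.13]{Xie2}. So these boundaries are tame as well. Tameness of the boundary passes to closed convex subspaces.

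For most of these examples some form of the Tits Alternative was already known, by arguments specific to each class. Theorem~\ref{A} uses no such structure in $X$.

\subsection{Earlier results}
After Tits's theorem on linear groups \cite{Tits}, the alternative was proved for cube complexes by Sageev--Wise \cite{SW}, for closed real analytic $4$-manifolds by Xie \cite{Xie4}, for $2$-dimensional complexes by Osajda--Przytycki \cite{OP}, and for a class of visibility spaces by Ji--Wu \cite{JW}. Adams and Ballmann \cite{AB} showed that amenable groups satisfy (1) or (2) in Theorem~\ref{A}. For tame boundaries, our theorem extends their conclusion to all groups without non-abelian free subgroups.

Much more is known about the existence of a single element with unbounded orbits. Besides \cite{NOP,HO}, Hou--Izeki--Ji--Karlsson--Wu \cite{HIJKW} proved that torsion subgroups of CAT(0) groups are finite, and Schillewaert \cite{Sch} proved a fixed point theorem for locally elliptic actions with a uniform elliptic gap. Both papers start, as we do, from Izeki's theorem on drift \cite{Izeki}. Corollary~\ref{C} assumes neither a bound on orders nor an elliptic gap, but its fixed point may lie at infinity.

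Several ideas below are adapted from elsewhere. Inequality \eqref{e:pi} is the $\pi$-convergence of Papasoglu--Swenson \cite{PS}. Theorem~\ref{E} is modelled on Ledrappier's invariance principle \cite{Led}, and its counting argument is close to Kaimanovich's ray criterion \cite{Kai}. Maximal configurations are a measurable analogue of the incompressible sets of Guralnik--Swenson \cite{GS}. The perturbation scheme of Section~\ref{s:proof} follows the variational principle of Borwein--Preiss \cite{BP}.

\subsection{What remains open}
Tameness is used only in Proposition~\ref{p:indep}, and only for almost every limit point of one random walk. A positive answer to the following question would therefore give the Tits Alternative for all CAT(0) groups.

\begin{qmain}
Let $\Gamma$ act geometrically on a proper CAT(0) space. Does every symmetric random walk on a subgroup of $\Gamma$, with finite second moment and positive drift, converge almost surely to a tame point?
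\end{qmain}

\section{The Tits cone and the random walk}\label{s:cone}

Until the end of Section~\ref{s:proof}, the space $X$ is as in Theorem~\ref{A}, and $G$ fixes no point of $\partial X$ and preserves no flat. The isometry group of $X$ is second countable, so after passing to a dense subgroup we may assume that $G$ is countable.

\subsection{The Tits cone}
Let $Z$ be the Euclidean cone over $(\partial X,\angle)$, with $\partial X$ as its unit sphere. Write $|z|$ for the distance to the apex, and set
$$\ip{x}{y}=|x|\,|y|\cos\angle(x,y),\qquad\text{so that}\qquad d(x,y)^2=|x|^2+|y|^2-2\ip xy.$$
We use the following standard facts; see \cite[Chapters II.2, II.3, II.8, II.9]{BH}.

\begin{itemize}
\item $Z$ is a complete CAT(0) space. It has finite geometric dimension $D$, in the sense of \cite{Kleiner}. The point $z_s$ at fraction $s$ of a segment $[x,y]$ satisfies
\begin{equation}\label{e:norm}
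|z_s|^2=(1-s)|x|^2+s|y|^2-s(1-s)\,d(x,y)^2.
\end{equation}
The function $\ip{\cdot}{z}$ is concave, positively homogeneous and $|z|$-Lipschitz.

\item The visual topology of $\partial X$ induces a coarser topology on $Z$, which is metrizable and in which the sets $\{|z|\leq R\}$ are compact. The norm is continuous in it, and $\ip{\cdot}{\cdot}$ is upper semicontinuous. \emph{Topological and measurable notions in $Z$ refer to this topology}, unless we say `metric'.

\item For $z\in Z$, let $\beta_z$ be $|z|$ times the Busemann function on $X$ of the direction of $z$, normalized by $\beta_z(o)=0$. It is convex and depends continuously on $z$. Its asymptotic slope along a ray towards $\zeta\in\partial X$ is $-\ip z\zeta$. Moreover
\begin{equation}\label{e:cocycle}
\beta_z((gh)^{-1}o)=\beta_z(h^{-1}o)+\beta_{hz}(g^{-1}o).
\end{equation}

\item If $\angle(\zeta,\zeta')=\pi$, then $\ip z\zeta+\ip z{\zeta'}\leq0$ for all $z$. The set $P(\zeta,\zeta')$ where equality holds is the cone over the union of $\{\zeta,\zeta'\}$ and all geodesics from $\zeta$ to $\zeta'$. It is the parallel set of the line through $\zeta$ and $\zeta'$. Hence it is convex and splits as the product of this line with a convex subcone.
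\end{itemize}

Finite dimensionality enters through the following versions of the theorems of Helly and Jung.

\begin{theorem}\label{t:HJ}
Let $W$ be a complete CAT(0) space of geometric dimension at most $D$.
\begin{enumerate}
\item \cite{Kleiner,Ivanov} A finite family of convex subsets of $W$ has a common point provided any $D+1$ or fewer of them do.
\item \cite[Theorem 1.3]{CL} A subset of $W$ of diameter $\delta$ has circumradius at most $\delta\sqrt{D/(2D+2)}$.
\end{enumerate}
\end{theorem}

\subsection{The random walk}
Fix a symmetric probability measure $\mu$ on $G$ with full support and $\sum\mu(g)\,d(o,go)^2<\infty$. Let $(\Omega,\PP)=(G^\Z,\mu^\Z)$, with the shift $(T\omega)_n=\omega_{n+1}$. For $n\geq0$ put
$$w_n=\omega_1\cdots\omega_n,\qquad w_{-n}=\omega_0^{-1}\omega_{-1}^{-1}\cdots\omega_{1-n}^{-1}.$$
We call $\omega_{\leq0}=(\omega_n)_{n\leq0}$ the \emph{past} and $(\omega_n)_{n\geq1}$ the \emph{future}.

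\begin{theorem}[{\cite[Theorem A]{Izeki}, \cite{KM}}]\label{t:KM}
Under our assumptions the drift $\ell=\lim d(o,w_no)/n$ is positive. Almost surely there is a geodesic ray $\rho$ from $o$ such that $d(w_no,\rho(\ell n))=o(n)$.
\end{theorem}

Let $\xi'=\lim w_no$ and $\xi=\lim w_{-n}o$ as $n\to+\infty$. These points are independent and have the same law $\nu$. They satisfy $\xi(T\omega)=\omega_1^{-1}\xi(\omega)$ and $\xi'(T\omega)=\omega_1^{-1}\xi'(\omega)$. The support $M$ of $\nu$ is a $G$-invariant subset of the limit set.

Let $\Pi$ be the smallest closed convex subcone of $Z$ containing $M$, and define
$$F(z)=\sup_{\zeta\in M}\big(-\ip z\zeta\big).$$
The function $F$ is $G$-invariant, convex, positively homogeneous, $1$-Lipschitz and lower semicontinuous. By semicontinuity, the supremum may be taken over any dense subset of $M$.

\begin{lemma}\label{l:R}
There is $R\geq1$ such that $|z|\leq R\,F(z)$ for all $z\in\Pi$.
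\end{lemma}

\begin{proof}
By compactness it is enough to show that $A=\{z\in\Pi: |z|=1,\ F(z)\leq0\}$ is empty. If $z\in A$, then $\{x:\ip xz\geq0\}$ is a closed convex cone containing $M$, so it contains $\Pi$. Thus $A$ has diameter at most $\sqrt2$. If $A$ is non-empty, its circumradius is less than $1$ by Theorem~\ref{t:HJ}(2). Its circumcentre is then a $G$-fixed point other than the apex, which gives a fixed point in $\partial X$.
\end{proof}

\section{Ping-pong}\label{s:pp}

\begin{lemma}\label{l:dual}
For all $a^-,a^+\in M$ there are $a_n\in G$ with $a_no\to a^+$ and $a_n^{-1}o\to a^-$.
\end{lemma}

\begin{proof}
Fix a metric on the compactification $\overline X$. In probability, $w_no$ is asymptotic to $w_{\lfloor n/2\rfloor}o$. In the same way $w_n^{-1}o$ is asymptotic to $\omega_n^{-1}\cdots\omega_{\lfloor n/2\rfloor+1}^{-1}o$, which is independent of $w_{\lfloor n/2\rfloor}$. Hence $(w_no,w_n^{-1}o)$ converges in law to $\nu\otimes\nu$, whose support is $M\times M$.
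\end{proof}

The next statement gives Theorem~\ref{D} on taking $\tau=\cos r$.

\begin{prop}\label{p:pingpong}
Let $N\subset Z$ be compact and $G$-invariant, and let $\tau>0$. Suppose that for $\nu$-almost every $\zeta$ there is $x\in N$ with $\ip x\zeta\geq\tau$. If $G$ contains no Schottky group, then almost surely there is $x\in N$ with
$$\ip x\xi\geq\tau\quad\text{and}\quad\ip x{\xi'}\geq-\tau.$$
\end{prop}

\begin{proof}
The event is $T$-invariant, so assume that it has probability $0$. Sample four points $\zeta_1,\dots,\zeta_4$ independently from $\nu$. The compact sets $K_i=\{x\in N:\ip x{\zeta_i}\geq\tau\}$ are non-empty, and $\ip x{\zeta_j}<-\tau$ whenever $x\in K_i$ and $j\neq i$. By upper semicontinuity these strict inequalities persist on a compact neighbourhood $U_i$ of $K_i$ in $N$.

Take $a_n$ with $a_no\to\zeta_1$ and $a_n^{-1}o\to\zeta_2$, and put $L_n=d(o,a_no)$. Suppose that, along a subsequence, $x_n\to x$ and $a_nx_n\to x'$ in $N$. The average slope of the convex function $\beta_{x_n}$ on $[o,a_n^{-1}o]$ is at least its average slope on any initial segment. The same holds for $\beta_{a_nx_n}$ on $[o,a_no]$. Therefore
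$$\liminf\frac{\beta_{x_n}(a_n^{-1}o)}{L_n}\geq-\ip x{\zeta_2},\qquad
\liminf\frac{\beta_{a_nx_n}(a_no)}{L_n}\geq-\ip{x'}{\zeta_1}.$$
The two numerators have sum zero by \eqref{e:cocycle}, so
\begin{equation}\label{e:pi}
\ip x{\zeta_2}+\ip{x'}{\zeta_1}\geq0.
\end{equation}
If $x\in U_i$ with $i\neq2$, then $x'\in K_1$ and the first lower limit exceeds $\tau$.

By compactness, for large $n$ the element $a=a_n$ satisfies $ax\in U_1$ and $\beta_x(a^{-1}o)\geq1$ for all $x\in U_i$, $i\neq2$. The symmetric statement holds for $a^{-1}$, with the indices $1$ and $2$ exchanged. Choose $b$ in the same way from $\zeta_3$ and $\zeta_4$.

Let $w$ be a reduced word of length $k$ in $a,b$, and take $x$ in the attracting set $U_i$ of its rightmost letter. Then \eqref{e:cocycle} gives $|x|\,d(o,wo)\geq\beta_x(w^{-1}o)\geq k$. So $a$ and $b$ generate a Schottky group.
\end{proof}

\section{Configurations}\label{s:conf}

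For a finite or countable set $I$, let $\widehat T(\omega,z)=(T\omega,\omega_1^{-1}z)$ on $\Omega\times\Pi^I$.

\begin{definition}
A \emph{configuration} is an ergodic $\widehat T$-invariant probability measure on $\Omega\times\Pi^I$ with marginal $\PP$ on $\Omega$. We view it as a family $f=(z_i)_{i\in I}$ of random points of $\Pi$.
\end{definition}

For example, $(\xi,\xi')$ is a configuration. Forgetting points, or adjoining an equivariant measurable function of $(\omega,f)$, gives a new configuration.

\begin{lemma}\label{l:lune}
Every point $z$ of a configuration satisfies $\ip z\xi+\ip z{\xi'}=0$ almost surely. In particular $\angle(\xi,\xi')=\pi$, and $\nu$ has no atoms.
\end{lemma}

\begin{proof}
By \eqref{e:cocycle}, the forward Birkhoff sums of the integrable function $\beta_z(\omega_1o)$ are $\beta_z(w_no)$, and its backward sums are $-\beta_z(w_{-n}o)$. By Theorem~\ref{t:KM} the averages tend to $-\ell\ip z{\xi'}$ and $\ell\ip z\xi$. These limits agree by the ergodic theorem. For the last assertion take $z=\xi$, and recall that $\xi$ and $\xi'$ are independent with law $\nu$.
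\end{proof}

So configurations lie in $P(\xi,\xi')$. Using the product decomposition of this set we write $z=t(z)\xi+z^\perp$, where $t(z)=\ip z\xi$ and $-\xi$ means $\xi'$. Then
$$\ip z{z'}=t(z)t(z')+\ip{z^\perp}{z'^\perp},\qquad F(z)\geq|t(z)|.$$
Since $\Pi$ is a convex cone containing $\xi$ and $\xi'$, it contains $\lambda\xi+\sigma z^\perp$ for all $\lambda\in\R$ and $\sigma\geq0$.

By ergodicity the numbers $\ip{z_i}{z_j}$, $t(z_i)$ and $F(z_i)$ are almost surely constant. We call them the \emph{data} of $f$.

\begin{definition}
A point $z$ of a configuration is a \emph{past point} if $F(z)=t(z)$, and a \emph{future point} if $F(z)=-t(z)$. It is \emph{admissible} if $F(z)=t(z)=1$.
\end{definition}

Admissible points have norm in $[1,R]$.

\begin{lemma}\label{l:past}
A point of a configuration which is independent of $\xi'$ is a past point. In particular, $\xi$ is admissible.
\end{lemma}

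\begin{proof}
Almost surely the closed condition $-\ip z\zeta\leq t(z)$ holds for $\nu$-almost every $\zeta$. Hence it holds for all $\zeta\in M$.
\end{proof}

For a compact $G$-invariant set $S\subset M\times M\times\Pi^I$, let $\mathcal M(S)$ be the set of $\widehat T$-invariant probability measures with marginal $\PP$ for which $(\xi,\xi',z)\in S$ almost surely.

\begin{lemma}\label{l:KB}
The set $\mathcal M(S)$ is weakly compact, and contains almost every ergodic component of each of its elements. It is non-empty if the fibre of $S$ over $(\xi,\xi')$ is almost surely non-empty.
\end{lemma}

\begin{proof}
The fixed marginal gives tightness. By Lusin's theorem, $(\xi,\xi')$ is continuous on compact subsets of $\Omega$ of measure arbitrarily close to $1$. So the condition $(\xi,\xi',z)\in S$ passes to weak limits. Ergodic components have marginal $\PP$ because $\PP$ is ergodic. For the last assertion, push $\PP$ forward by a measurable section, and take a limit of Ces\`aro averages under $\widehat T$.
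\end{proof}

Distances can decrease in such limits. The following notion prevents this.

\begin{definition}
A configuration $(z_i')_{i\in I}$ \emph{dominates} $f=(z_i)_{i\in I}$ if, for all $i,j$,
$$|z_i'|=|z_i|,\quad t(z_i')=t(z_i),\quad F(z_i')\leq F(z_i),\quad\ip{z_i'}{z_j'}\geq\ip{z_i}{z_j}.$$
We call $f$ \emph{maximal} if every configuration dominating it has the same data. An \emph{extension} of $f$ is a configuration with a larger index set whose restriction to $I$ has the same data as $f$.
\end{definition}

An extension may change the law of the old points, but we keep their names. Let $S_f$ be the compact $G$-invariant set of all $(\zeta,\zeta',(x_i))\in M\times M\times\Pi^I$ such that
\begin{gather*}
|x_i|=|z_i|,\quad F(x_i)\leq F(z_i),\quad\ip{x_i}{x_j}\geq\ip{z_i}{z_j},\\
\ip{x_i}\zeta\geq t(z_i),\quad\ip{x_i}{\zeta'}\geq-t(z_i).
\end{gather*}
The configurations dominating $f$ are exactly the ergodic elements of $\mathcal M(S_f)$.

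\begin{lemma}\label{l:max}\
\begin{enumerate}
\item Every finite configuration is dominated by a maximal one. If the former extends a maximal configuration $f$, so does the latter.
\item Let $f$ be finite and maximal, and let $J(q)=\alpha|q|^2+\sum\lambda_i\ip q{z_i}$ with $\lambda_i\geq0$. Among the extensions $(f,q)$ with $q$ admissible, the supremum of $J(q)$ is attained by a maximal configuration.
\item A sequence of finite maximal configurations $f_n$, each extending the previous one, has a common extension.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Given a finite configuration $g$, maximize the integral of the bounded upper semicontinuous function $\sum\ip{x_i}{x_j}-\sum F(x_i)$ over $\mathcal M(S_g)$, and pass to an ergodic component. The result is maximal. If $g$ extends $f$, the corresponding restriction dominates $f$, and so has the same data.

(2) Maximize the integral of $J$ in the same way, over the compact set given by the conditions of $S_f$ together with $F(q)\leq1$ and $\ip q\zeta\geq1$. The point $q=\xi$ is a competitor. Now apply (1), which preserves admissibility and does not decrease $J$.

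(3) For each $n$, fill in the coordinates $z_i$ missing from $f_n$ by $|z_i|\xi$. An ergodic component of a weak limit dominates every $f_n$ on its index set, and hence extends it.
\end{proof}

\section{The entropy inequality}\label{s:ent}

A point $z$ of a configuration with $z^\perp\neq0$ determines a geodesic from $\xi$ to $\xi'$ through the direction of $z$, namely
$$\gamma_z(r)=(\cos r)\,\xi+(\sin r)\,z^\perp/|z^\perp|.$$

\begin{prop}\label{p:entropy}
Let $\gamma=(\gamma_1,\dots,\gamma_m)$ be random geodesics from $\xi$ to $\xi'$ such that the law of $(\omega,\gamma)$ is $\widehat T$-invariant. Then, for $0<r<1$,
$$I\big(\omega_1\,;\,(\omega_{\leq0},\gamma(r))\big)\leq3mC\ell r.$$
\end{prop}

\begin{proof}
Write $x_k=w_ko$. The error terms $o(n)$ below are meant in probability. They come from Theorem~\ref{t:KM} and stationarity.

Let $P_i$ be the point at distance $2\ell n$ from $x_n$ on the ray $[x_n,\gamma_i(r))$. The point at the same distance on $[x_n,\xi)$ is within $o(n)$ of $x_{-n}$. Comparison angles between two rays are bounded by their Tits angle, so $d(P_i,x_{-n})\leq2\ell rn+o(n)$.

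Fix a cover of $B(o,3\ell rn)$ by at most $e^{3C\ell rn}$ unit balls, and translate it by $w_{-n}$. Let $V$ record, for each $i$, the index of a ball containing $P_i$, with a default index if there is none. Let $Q=(Q_1,\dots,Q_m)$ be the centres of these balls. Then $Q$ is a function of $(\omega_{\leq0},V)$, and $d(P_i,Q_i)\leq1$ with probability tending to $1$. By the chain rule and independence of the increments,
$$\sum_{k=0}^{n-1}I\big(\omega_{k+1};(\omega_{\leq k},V)\big)=I\big((\omega_1,\dots,\omega_n);V\mid\omega_{\leq0}\big)\leq 3mC\ell rn.$$
So there is $k=k(n)\in[0,n)$ with
\begin{equation}\label{e:info}
I\big(\omega_{k+1};(\omega_{\leq k},w_k^{-1}Q)\big)\leq3mC\ell r.
\end{equation}
Pass to a subsequence along which $(n-k)/n\to u\in[0,1]$. Define $\rho>0$ and $r'\in[r,\pi)$ by
$$(2\cos r-u,\ 2\sin r)=\rho\,(\cos r',\ \sin r').$$

We claim that, seen from $x_k$, the point $P_i$ is close to $\gamma_i(r')$. First, $x_k$ is within $o(n)$ of the point of $[x_n,\xi)$ at distance $u\ell n$ from $x_n$. Comparison of angles then gives
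$$d(x_k,P_i)\leq\rho\ell n+o(n).$$
Second, let $\beta=\beta_{\gamma_i(r')}$. By convexity its slope along $[x_n,P_i]$ is at most $-\cos(r'-r)$. Also $\beta(x_n)-\beta(x_k)=u\ell n\cos r'+o(n)$. Hence
$$\beta(P_i)-\beta(x_k)\leq-\ell n\big(2\cos(r'-r)-u\cos r'\big)+o(n)=-\rho\ell n+o(n).$$
Thus $\beta$ has average slope $-1+o(1)$ on $[x_k,P_i]$, and by convexity on every initial segment of it. A ray along which a Busemann function has slope $-1$ ends at the centre of that function. By compactness of $\overline X$, the distance in $\overline X$ between $w_k^{-1}Q_i$ and $w_k^{-1}\gamma_i(r')$ therefore tends to $0$ in probability.

By stationarity, $(T^k\omega,w_k^{-1}Q)$ converges in law to $(\omega,\gamma(r'))$. Mutual information is lower semicontinuous under convergence in law, so \eqref{e:info} gives the required bound with $\gamma(r')$ in place of $\gamma(r)$. Since $r\leq r'<\pi$, the tuple $\gamma(r)$ is a function of $\xi$ and $\gamma(r')$. The result follows.
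\end{proof}

\emph{From now until the end of Section~\ref{s:proof}, we assume that $\nu$-almost every point is tame.}

\begin{prop}\label{p:indep}
The following hold in every configuration.
\begin{enumerate}
\item For each point $z$ and all sufficiently small $\sigma>0$, the point $\xi+\sigma z^\perp$ is a past point and $\xi'+\sigma z^\perp$ is a future point.
\item The family of all past points is independent of the future. The family of all future points is independent of the past.
\end{enumerate}
\end{prop}

\begin{proof}
The time reversal $\omega_n\mapsto\omega_{1-n}^{-1}$ preserves $\PP$ and exchanges past and future, so we only treat past points. It is enough to consider finitely many points $z_1,\dots,z_m$. We may discard those with $z_i^\perp=0$, which are functions of the past. Put $\gamma=(\gamma_{z_1},\dots,\gamma_{z_m})$.

Consider the infimum of the branching times of these geodesics in $(0,1)$, with value $1$ if there are none. It is almost surely positive by tameness. It is $\widehat T$-invariant, and it is measurable because its strict sublevel sets are analytic. So it is almost surely constant. Fix a smaller number $s>0$.

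For $0<r\leq s$, the pair $(\xi,\gamma(r))$ determines $\gamma(s)$ on a set of full measure, since two different continuations would branch before time $s$. Thus, by Proposition~\ref{p:entropy},
$$I\big(\omega_1;(\omega_{\leq0},\gamma(s))\big)\leq I\big(\omega_1;(\omega_{\leq0},\gamma(r))\big)\leq3mC\ell r.$$
Letting $r\to0$ shows that $\omega_1$ is independent of $(\omega_{\leq0},\gamma(s))$. By invariance, $\omega_{k+1}$ is independent of $(\omega_{\leq k},\gamma(s))$ for every $k\geq0$. Hence $(\omega_{\leq0},\gamma(s))$ is independent of the future.

For small $\sigma$, the point $\xi+\sigma z_i^\perp$ is a function of $(\xi,\gamma(s))$. So (1) follows from Lemma~\ref{l:past}.

For (2), suppose that $z=z_i$ is a past point. It suffices to show that $z$ is a function of $(\xi,\gamma_z(s))$. Write $z=|z|\gamma_z(r_0)$, where $|z|$ and $r_0$ are constants. The claim is clear if $r_0\leq s$. Otherwise, given $\xi$, choose any $\zeta\in M$ with $\angle(\xi,\zeta)=\pi$. We have $-\ip z\zeta\leq F(z)=\ip z\xi$, so $z\in P(\xi,\zeta)$. Therefore $\gamma_z(r_0)$ is the point at distance $r_0-s$ along the geodesic from $\gamma_z(s)$ to $\zeta$. This geodesic is unique, having length $\pi-s$.
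\end{proof}

\section{Enlarging a configuration}\label{s:ext}

The first construction uses the failure of ping-pong to move an admissible point slightly away from $\xi$.

\begin{prop}\label{p:move}
Assume that $G$ contains no Schottky group. Let $f$ be a finite maximal configuration, let $p$ be an admissible point of $f$, and let $0<\eps<1$. Then there is a maximal extension $(f,\eta)$ such that
$$|\eta|=|p|,\qquad F(\eta)\leq1,\qquad t(\eta)=1-\eps,$$
and $\ip\eta c\geq\ip pc$ for every future point $c$ of $f$.
\end{prop}

\begin{proof}
Write $f=(z_i)_{i\in I}$. Let $I'\subset I$ index the future points, and put $a_i=\ip p{z_i}$ for $i\in I'$. Let $N$ be the support of the law of $p$. By Proposition~\ref{p:indep}, the point $p$ is independent of the future. As $\omega_1^{-1}p$ has the same law as $p$, the compact set $N$ is $G$-invariant. Its points $x$ satisfy $|x|=|p|$ and $F(x)\leq1$, and the law of $(p,\xi')$ has support $N\times M$.

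\smallskip
\noindent\emph{Claim. For all $\zeta,\zeta'\in M$ and $x\in N$ there is $(x_i)_{i\in I}$ such that $(\zeta,\zeta',(x_i))\in S_f$ and $\ip x{x_i}\geq a_i$ for $i\in I'$.}
\smallskip

Let $g$ be the tuple consisting of $\xi'$, the points $z_i$ for $i\in I'$, and the points $\xi'+\sigma z_i^\perp$ for $i\in I$. For small $\sigma$ these are all future points, so $g$ is independent of $\xi$ by Proposition~\ref{p:indep}. The product structure of $P(\xi,\xi')$ recovers $f$ from $\xi$ and $g$. Thus $f=\Phi(\xi,g)$ for a measurable map $\Phi$, which we choose so that it copies the coordinates indexed by $I'$ from $g$. By Fubini's theorem, almost every sample of the configuration has the following properties:
\begin{gather*}
\ip p{z_i}=a_i\quad\text{for }i\in I',\\
(\theta,\xi',\Phi(\theta,g))\in S_f\quad\text{for $\nu$-almost every }\theta.
\end{gather*}
Choose such samples $(p_k,\xi_k',g_k)$ with $(p_k,\xi'_k)\to(x,\zeta')$, and corresponding points $\theta_k\to\zeta$. Any limit point of $\Phi(\theta_k,g_k)$ satisfies the claim, by closedness of $S_f$ and upper semicontinuity.

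\smallskip
Let $S$ be the set of all $(\zeta,\zeta',(x_i),x)$ as in the claim for which, in addition, $\ip x\zeta\geq1-\eps$ and $\ip x{\zeta'}\geq-(1-\eps)$. It is compact and $G$-invariant. Since $\ip p\xi=1$, Proposition~\ref{p:pingpong} applies to $N$ with $\tau=1-\eps$. Together with the claim, it shows that the fibre of $S$ over $(\xi,\xi')$ is almost surely non-empty.

By Lemma~\ref{l:KB} there is a configuration in $\mathcal M(S)$. Its restriction to $I$ dominates $f$, so it extends $f$. Its last point $\eta$ has the required properties. These survive when we pass to a dominating maximal configuration.
\end{proof}

The second construction replaces a point by a past point, while keeping a definite fraction of its displacement away from $\xi$.

\begin{prop}\label{p:helly}
Let $z$ be a point of a configuration $f$, with $F(z)\leq1$ and $t(z)=1-\eps$, where $0<\eps<1$. Then one can adjoin to $f$ a past point $q$ such that
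$$1-\eps\leq t(q)\leq1-\frac{\eps}{D+1}$$
and $\ip qc\geq\ip zc$ for every past point $c$ of $f$.
\end{prop}

\begin{proof}
Let $\mathbf c=(c_i)$ consist of $\xi$ and the past points of $f$, and let $a_i$ be the constant $\ip z{c_i}$. The set
$$K(\mathbf c)=\{x\in\Pi: F(x)\leq1\text{ and }\ip x{c_i}\geq a_i\text{ for all }i\}$$
is convex, and it is compact by Lemma~\ref{l:R}.

Condition on a typical value of $\mathbf c$, and take independent samples $(z_j,\xi_j')_{j\geq1}$ of $(z,\xi')$. By Proposition~\ref{p:indep} the $\xi_j'$ have law $\nu$, so they are dense in $M$. All $z_j$ lie in $K(\mathbf c)$, and
$$-\ip{z_j}{\xi_j'}=1-\eps,\qquad-\ip{z_k}{\xi_j'}\leq1\quad\text{for all }j,k.$$
Consider the compact convex sets
$$K_j=\Big\{x\in K(\mathbf c): -\ip x{\xi_j'}\leq1-\frac{\eps}{D+1}\Big\}.$$
Given $D+1$ distinct indices $j$, the barycentre of the corresponding points $z_j$ lies in all the corresponding sets $K_j$, by Jensen's inequality. By Theorem~\ref{t:HJ}(1) and compactness, all the $K_j$ have a common point. By density of the $\xi'_j$, their intersection is
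$$\Big\{x\in K(\mathbf c): F(x)\leq1-\frac{\eps}{D+1}\Big\}.$$

Let $q$ be the unique point of least norm in this compact convex set. It is an equivariant Borel function of $\mathbf c$. Hence it is independent of the future, and it is a past point by Lemma~\ref{l:past}. This gives the upper bound on $t(q)=F(q)$. The lower bound is the constraint coming from $c_i=\xi$.
\end{proof}

\section{Free subgroups}\label{s:proof}

If the limit set contains at most countably many wild points, then $\nu$-almost every point is tame, because $\nu$ has no atoms. So Theorem~\ref{A} follows from the next statement.

\begin{theorem}\label{t:main}
If $\nu$-almost every point is tame, then $G$ contains a Schottky group.
\end{theorem}

Assume for a contradiction that $G$ contains no Schottky group.

\subsection{An extremal point}
Let $h$ be a point of a finite maximal configuration, with $|h|\leq R$. To \emph{mark} $h$ means to choose $0<\sigma_h\leq1/R$ as in Proposition~\ref{p:indep}(1), to put $y_h=\sigma_hh^\perp$, to adjoin the past point $\xi+y_h$ and the future point $\xi'+y_h$, and to pass to a dominating maximal configuration.

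The last step preserves the description of the two new points. Indeed, domination preserves norms, values of $t$, past points and future points, and it does not decrease inner products with $h$. Likewise we may adjoin the midpoint of two points and pass to a dominating maximal configuration. The new point is still their midpoint, since their distance is unchanged and its distances to them have not increased.

Note that $|y_h|\leq1$, and that $\ip q{y_h}=\ip q{\xi+y_h}-1$ for admissible $q$.

We construct finite maximal configurations $f_n$, each extending the previous one, admissible points $p_n$ of $f_n$, and functions
\begin{equation}\label{e:J}
J_n(q)=\alpha_n|q|^2+\sum\lambda_i\ip q{y_i}+\mathrm{const}
\end{equation}
of an admissible point $q$. The sum is finite, the \emph{weights} $\lambda_i$ are positive, and each $y_i$ comes from a marked point of $f_n$. We require that
\begin{equation}\label{e:opt}
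J_n(q)\leq J_n(p_n)\quad\text{for every extension $(f_n,q)$ with $q$ admissible.}
\end{equation}
Start with $J_0(q)=|q|^2$ and the empty configuration, and apply Lemma~\ref{l:max}(2) to obtain $f_0$ and $p_0$. Stage $n\geq0$ has four steps.

\begin{enumerate}
\item Mark $p_n$, and write $\sigma=\sigma_{p_n}$. Choose $\eps_n>0$ with $\eps_n\leq4^{-n-1}\sigma$. If $n\geq1$, require also $\eps_n\leq\eps_{n-1}/2$. If $n=0$, require $3\eps_0^2(R+3)\leq1/(2D+2)$.

\item Adjoin the point $\eta_n$ given by Proposition~\ref{p:move} for $p_n$ and $\eps_n$.

\item Adjoin and mark a point $h_n$, which is either one of the $p_j,\eta_j$ with $j\leq n$, or the midpoint of two of $h_0,\dots,h_{n-1}$. We schedule these choices so that $\mathcal H=\{h_0,h_1,\dots\}$ contains all $p_j$ and $\eta_j$ and is closed under midpoints.

\item Put $\theta_n=\sigma\eps_n^2/2$ and
$$J_{n+1}(q)=J_n(q)-\theta_n\,d(q,p_n)^2+\theta_n\eps_n^2\ip q{y_{h_n}}.$$
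Since $-d(q,p_n)^2=-|q|^2+(2/\sigma)\ip q{y_{p_n}}+\mathrm{const}$, this has the form \eqref{e:J}. Use Lemma~\ref{l:max}(2) to adjoin a maximizer $p_{n+1}$, and call the result $f_{n+1}$.
\end{enumerate}

We have $J_{n+1}(p_{n+1})\geq J_{n+1}(p_n)$ and $J_n(p_{n+1})\leq J_n(p_n)$. Subtracting gives $d(p_{n+1},p_n)^2\leq\eps_n^2\,d(p_{n+1},p_n)$, that is, $d(p_{n+1},p_n)\leq\eps_n^2$.

Let $f$ be a common extension of the $f_n$, given by Lemma~\ref{l:max}(3). In $f$ the points $p_n$ converge metrically to an admissible point $p$, which we adjoin, and
$$d(p_n,p)\leq2\eps_n^2.$$
The weights introduced at stages $n,n+1,\dots$ have sum at most $3\eps_n^2$. So $J_n$ converges uniformly on admissible points to a function
$$J(q)=\alpha|q|^2+\sum_i\lambda_i\ip q{y_i}+\mathrm{const},$$
where
\begin{equation}\label{e:weights}
\tfrac12\leq\alpha\leq1,\qquad(R+3)\sum_i\lambda_i\leq\frac1{2D+2}.
\end{equation}
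Passing to the limit in \eqref{e:opt}, we get $J(q)\leq J(p)$ for every admissible point $q$ of every extension of $f$.

\subsection{Orthogonality}
Put $\delta_n=d(p,\eta_n)$. Since $t$ is $1$-Lipschitz, $\delta_n\geq\eps_n>0$.

Suppose that $y$ comes from a point marked before $\eta_n$ was adjoined. Proposition~\ref{p:move}, applied to the future point $\xi'+y$, gives
\begin{equation}\label{e:lower}
\ip{\eta_n}y\geq\ip{p_n}y-\eps_n.
\end{equation}
Taking $y=y_{p_n}$ from step (1), and using $|\eta_n|=|p_n|$, we find
$$d(\eta_n,p_n)^2=2\big(|p_n|^2-\ip{\eta_n}{p_n}\big)\leq2\big(\eps_n+\eps_n/\sigma_{p_n}\big)\leq4^{-n}.$$
Hence $\delta_n\to0$.

\begin{lemma}\label{l:orth}
For every $h\in\mathcal H$ distinct from $p$, almost surely $\angle_p(\eta_n,h)\to\pi/2$.
\end{lemma}

\begin{proof}
Fix $n$ so large that $3R\delta_n^2\leq1$, and write $\eta,\eps,\delta$ for $\eta_n,\eps_n,\delta_n$. Let $z$ be the point at fraction $s\in(0,1]$ of $[p,\eta]$. Then $F(z)\leq1$ and $t(z)=1-s\eps$. Since $\big||\eta|^2-|p|^2\big|\leq4R\eps^2$, we have $\ip\eta p\geq|p|^2-3R\delta^2$. By concavity,
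$$\ip zp\geq|p|^2-3Rs\delta^2\geq0.$$

Set $g_i=\big(\ip z{y_i}-\ip p{y_i}\big)/s$. Call $i$ \emph{early} if its weight was introduced before stage $n$. By \eqref{e:lower} and concavity,
$$g_i\geq-\eps-2\eps^2\geq-2\eps\qquad\text{for early }i.$$
The other indices have total weight at most $3\eps^2\leq3\delta^2$, and satisfy $g_i\geq-\delta\geq-1$.

Apply Proposition~\ref{p:helly} to $z$. It gives a past point $q$ with $t(q)=1-e$, where $s\eps/(D+1)\leq e\leq s\eps$. Since $p$ and all $\xi+y_i$ are past points,
$$\ip qp\geq|p|^2-3Rs\delta^2,\qquad\ip q{y_i}\geq\ip z{y_i}-s\eps.$$
The point $q'=q/(1-e)$ is admissible. Using $|p|\geq1$ and $|q'|\leq R$, we get
\begin{align*}
|q'|^2-|p|^2&\geq2\ip{q'}p-2|p|^2\geq2(1+e)\ip qp-2|p|^2\geq2e-12Rs\delta^2,\\
\ip{q'}{y_i}-\ip p{y_i}&\geq\ip q{y_i}-Re-\ip p{y_i}\geq s\big(g_i-(R+1)\eps\big).
\end{align*}
Insert these bounds into $J(q')-J(p)\leq0$ and divide by $s$. This yields
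$$0\geq\frac{\eps}{D+1}-12R\delta^2-3\delta^2+\sum_{i\text{ early}}\lambda_i(g_i+2\eps)-(R+3)\,\eps\sum_i\lambda_i.$$
By \eqref{e:weights}, it follows that
$$\frac{\eps}{2D+2}+\sum_{i\text{ early}}\lambda_i(g_i+2\eps)\leq15R\delta^2.$$
Every term on the left is non-negative. So, as $n\to\infty$, we have $\eps=O(\delta^2)$, and $g_i=O(\delta^2)$ for each fixed $i$, uniformly in $s$.

The point $y_h$ is one of the $y_i$, and $\ip zh=t(z)t(h)+\ip z{y_h}/\sigma_h$. Hence $\ip zh-\ip ph=O(s\delta^2)$. By \eqref{e:norm}, also $|z|^2-|p|^2=O(s\delta^2)$. Therefore
$$d(z,h)^2-d(p,h)^2=O(s\delta^2).$$
Divide by $s$ and let $s\to0$. By the first variation formula \cite[II.3.6]{BH}, the left-hand side tends to $-2\delta\,d(p,h)\cos\angle_p(\eta,h)$. So $\cos\angle_p(\eta_n,h)=O(\delta_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix a typical sample of $f$, and let $K$ be the metric closure of $\mathcal H$ in $Z$. It is convex, and contains $p$ and all $\eta_n$. The completed tangent cone $T_pK$ is a complete CAT(0) space of geometric dimension at most $D$. Let $v_n\in T_pK$ be the unit vector pointing to $\eta_n$. The directions towards points of $\mathcal H$ are dense among the directions of $K$ at $p$. So Lemma~\ref{l:orth} gives
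\begin{equation}\label{e:last}
d(v_n,v)^2\longrightarrow1+|v|^2\qquad\text{for every }v\in T_pK.
\end{equation}
In particular, we can extract a subsequence whose diameter is less than $\sqrt{(2D+2)/D}$. By Theorem~\ref{t:HJ}(2) it lies in a ball of radius less than $1$. This contradicts \eqref{e:last} for the centre $v$ of that ball.
\end{proof}

\section{CAT(0) groups and locally elliptic actions}\label{s:cor}

\begin{proof}[Proof of Corollary~\ref{B}]
We first recall a standard observation. Let $\Lambda$ act geometrically on a proper CAT(0) space $W$, and let $S\subset\Lambda$ be finite. Then the centralizer of $S$ acts cocompactly on each closed convex set
$$W_a=\{x\in W: d(x,sx)\leq a\text{ for all }s\in S\}.$$
Indeed, if $\lambda^{-1}$ moves a point of $W_a$ into a fixed compact set, then the tuple $(\lambda^{-1}s\lambda)_{s\in S}$ takes one of finitely many values. If $S$ fixes a point of $\partial W$, then some $W_a$ is unbounded. The centralizer is then an infinite CAT(0) group, so it contains an element of infinite order \cite[Theorem 11]{Swenson}.

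Now let $\Gamma$ act geometrically on $X$, with $\partial X$ tame, and let $H\leq\Gamma$ contain no non-abelian free group. Ascending chains of virtually abelian subgroups of $\Gamma$ stabilize \cite[II.7.5]{BH}, so we may assume that $H$ is finitely generated.

Let $A\cong\Z^k$ be a free abelian subgroup of $\Gamma$ commuting with $H$, with $k\geq0$ maximal. By the Flat Torus Theorem \cite[II.7.1]{BH}, $\operatorname{Min}(A)=Y\times\R^k$. The centralizer $\Gamma_A$ of $A$ preserves this splitting and acts on $\R^k$ by translations. By the observation above, $\Gamma_A/A$ acts geometrically on $Y$.

The group $H$ fixes no point of $\partial Y$. Otherwise some $g\in\Gamma_A$ of infinite order modulo $A$ would satisfy $[g,H]\subset A$. Commutators act trivially on $\R^k$, while $A$ acts faithfully. So $g$ would commute with $H$, contradicting the maximality of $k$.

Being cocompact, $Y$ has at most exponential growth, and its Tits boundary is finite dimensional \cite[Theorem C]{Kleiner}. As $Y$ embeds convexly in $X$, its boundary is tame. By Theorem~\ref{A}, the group $H$ preserves a flat of $Y$, and hence a flat of $X$. It acts properly on this flat, so it is virtually abelian by Bieberbach's theorem.
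\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
Non-trivial elements of a Schottky group have unbounded orbits, so the first assertion follows from Theorem~\ref{A}. By Schur's theorem, a finitely generated torsion group acts on an invariant flat through a finite group. It therefore fixes a point of the flat.
\end{proof}

\end{document}
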